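\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\dfn#1{{\em #1}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{CP}}
\DeclareMathOperator{\Int}{Int}

\begin{document}
\title{Symplectic caps for weak fillings in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a weak symplectic filling of a contact manifold of any dimension embeds as a domain in a closed symplectic manifold. This answers a question of Conway and Etnyre, and shows that weakly semi-fillable contact structures are weakly fillable in all dimensions. The embedding can be chosen to be injective on rational homology. We also determine which rational cohomology classes of a contact manifold can be extended simultaneously over a symplectic cap.
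\end{abstract}

\maketitle

\section{Introduction}

A symplectic manifold with boundary is often best studied by placing it inside a closed one. For fillings of contact three-manifolds this can always be done. In higher dimensions it has been known to be possible for strong fillings, but not for weak ones.

Let $(M,\xi=\ker\alpha)$ be a closed contact manifold of dimension $2n-1\geq 3$, oriented by $\alpha\wedge(d\alpha)^{n-1}$. Following Massot, Niederkr\"uger and Wendl \cite{MNW}, we say that a closed two-form $\omega$ on $M$ \dfn{weakly dominates} $\xi$ if
\begin{equation}\label{dom}
\alpha\wedge(\omega+t\,d\alpha)^{n-1}>0\qquad\text{for all } t\geq 0.
\end{equation}
For $n=2$ this is the familiar condition $\omega|_\xi>0$. A compact symplectic manifold $(X,\omega)$ has \dfn{weakly convex boundary} if $\omega|_{T\partial X}$ weakly dominates a contact structure that induces the boundary orientation. It is then a \dfn{weak filling} of its boundary, and a \dfn{weak semi-filling} of each boundary component. To \dfn{cap off} a boundary component $M$ is to glue on a compact manifold $C$ with $\partial C=-M$ and to extend $\omega$ to a symplectic form on $X\cup C$. Our main result is the following.

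\begin{thm}\label{main}
Let $(M,\xi)$ be a closed connected contact manifold of dimension $2n-1\geq3$. There is a compact oriented manifold $C$ with $\partial C=-M$, simply connected if $n\geq 3$, such that every closed two-form that weakly dominates $\xi$ extends to a symplectic form on $C$ inducing its orientation. In particular, the boundary component $M$ of any weak filling or semi-filling of $(M,\xi)$ can be capped off.
\end{thm}

Capping off all but one, or all, of the boundary components gives two corollaries.

\begin{cor}\label{semi}
In every dimension, a weakly semi-fillable contact structure is weakly fillable. \qed
\end{cor}

\begin{cor}\label{closed}
In every dimension, a compact symplectic manifold with weakly convex boundary embeds as a domain in a closed symplectic manifold. \qed
\end{cor}

For $n=2$ the existence of caps for weak fillings, and with it both corollaries, is due to Eliashberg \cite{El04} and Etnyre \cite{Et04}. Caps for \emph{strong} fillings were constructed by Lisca and Mati\'c \cite{LM} in the Stein case, by Etnyre and Honda \cite{EH} and Gay \cite{Gay} for $n=2$, and by Conway and Etnyre \cite{CoEt} and Lazarev \cite{La} for all $n$. Conway and Etnyre asked whether weak fillings also embed in closed symplectic manifolds \cite[Question 1.10]{CoEt}; see also \cite[Section 5]{AEO}. Corollary~\ref{closed} answers this question.

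The proof in \cite{Et04} attaches Weinstein handles until the symplectic form becomes exact on the boundary. This is impossible when $n\geq3$. A Weinstein cobordism $W$ from $M$ to $M'$ is then built on $M'$ with handles of index at least three, so $H^2(W)\to H^2(M')$ is injective, and a class that is nonzero on $M$ stays nonzero on $M'$. Instead of killing the class of $\omega$, we extend it over the cap. There is no obstruction to this in complex bordism, and we show that a topological extension can be turned into a symplectic one.

The same method controls all of the rational cohomology of a cap. For a compact manifold $N$ with boundary $M$, let $L(N)$ be the image of $H^*(N;\Q)\to H^*(M;\Q)$. Strong caps and stably complex fillings are defined in Section~\ref{background}.

\begin{thm}\label{classes}
Let $(M,\xi)$ be a closed contact manifold of dimension $2n-1\geq3$, not necessarily connected, and let $L\subset H^*(M;\Q)$. Then $L=L(C)$ for a connected strong cap $C$ if and only if $L=L(N)$ for a connected stably complex filling $N$. In that case, if $n\geq3$ and $L$ vanishes in degree one, $C$ can be taken simply connected. If $M$ is connected, then $L=H^{\rm even}(M;\Q)$ always occurs.
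\end{thm}

Thus the only obstructions to extending rational classes over a cap are topological. Taking $N$ to be a weak filling sharpens Corollary~\ref{closed}, in a way that to our knowledge is new even in dimension four.

\begin{thm}\label{inject}
A compact connected symplectic manifold $(X,\omega)$ of dimension at least four with weakly convex boundary embeds as a domain in a closed symplectic manifold $(\widehat X,\widehat\omega)$ so that $H_*(X;\Q)\to H_*(\widehat X;\Q)$ is injective. If $[\omega]$ is rational, then $[\widehat\omega]$ can be taken rational.
\end{thm}

The inequality \eqref{dom} is needed for every $t$: in Section~\ref{background} we give a symplectic six-manifold that cannot be capped off, although \eqref{dom} fails only at $t=1$. We do not settle whether Theorem~\ref{main} holds for $n\geq3$ when $\alpha$ satisfies \eqref{dom} but is not a contact form. That problem includes the case of symplectic fibrations over the circle, which Eliashberg \cite{El04} treated for $n=2$; compare \cite[Question 5.1]{AEO}.

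\section{Fillings, caps and cobordisms}\label{background}

Contact structures are cooriented throughout, and $n\geq2$. Condition \eqref{dom} does not depend on the choice of the positive contact form $\alpha$. By \cite[Theorem D]{MNW}, a boundary is weakly convex exactly when it is strictly pseudoconvex for some almost complex structure tamed by $\omega$. The germ of a symplectic form along a hypersurface is determined by its restriction to the hypersurface. So two symplectic manifolds can be glued along oppositely oriented boundary components on which their forms agree.

A \dfn{strong cap} for $(M,\xi)$ is a compact symplectic manifold $(C,\omega_C)$ with $\partial C=-M$ and a collar $[1,1+\epsilon)\times M$ on which $\omega_C=d(s\alpha)$, for some contact form $\alpha$ for $\xi$. The next lemma is a version of the collar arguments in \cite{El04,MNW}.

\begin{lem}\label{glue}
Let $C$ be a strong cap for $(M,\xi)$ and let $\omega$ weakly dominate $\xi$. If $[\omega]$ lies in the image of $H^2(C;\R)\to H^2(M;\R)$, then $\omega$ extends to a symplectic form on $C$ inducing the same orientation as $\omega_C$.
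\end{lem}

\begin{proof}
Choose a closed two-form $\eta$ on $C$ whose class restricts to $[\omega]$. After subtracting an exact form, we may assume that near $M$ it is the pullback of $\omega$ to the collar. For large $R$ the form $R\omega_C+\eta$ is symplectic. In the coordinate $t=Rs$ it equals $\omega+d(t\alpha)$ near $M=\{t=R\}$. Extend it by the same formula over an extra collar $[0,R]\times M$. There
\[
(\omega+d(t\alpha))^n=n\,dt\wedge\alpha\wedge(\omega+t\,d\alpha)^{n-1}>0
\]
by \eqref{dom}, and the form restricts to $\omega$ on $\{0\}\times M$.
\end{proof}

Here is the example promised in the introduction. Let $(X,\omega)$ be a strong cap for an overtwisted five-manifold $(M,\ker\beta)$, with $\omega|_{TM}=d\beta$. The contact form $\alpha=-\beta$ induces the boundary orientation of $X$, and
\[
\alpha\wedge(\omega+t\,d\alpha)^2=(1-t)^2\,\alpha\wedge(d\alpha)^2 .
\]
If $X$ were a domain in a closed symplectic manifold, its complement would be a strong filling of $(M,\ker\beta)$. No such filling exists by \cite{Ni,BEM}, since every symplectic six-manifold is semipositive.

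\smallskip
We regard an \dfn{almost contact structure} on $M$ as a complex structure on $\R\oplus TM$. A contact structure $\xi$ determines one, $J_\xi$, up to homotopy, with $\R$ the direction of the symplectization. A \dfn{stably complex filling} of $(M,\xi)$ is a compact manifold $N$ with $\partial N=M$, together with a complex structure on some $TN\oplus\R^{2k}$ that equals $J_\xi\oplus i$ along $M$. Here $\R$ is identified with the outward normal. A weak filling is an example, because $\omega|_\xi$ and $d\alpha|_\xi$ are homotopic through nondegenerate forms.

One \dfn{reverses} a stable complex structure by adding a trivial summand $\C$ with the conjugate structure. This is the inverse operation in complex bordism. It reverses the orientation and, up to homotopy, exchanges the roles of the inward and outward normals along the boundary. In particular, a reversed strong cap is a stably complex filling.

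The inclusion $SO(2n)/U(n)\to SO/U$ is $(2n-1)$--connected, which has two consequences. First, a stable complex structure on a $2n$--dimensional cobordism with handles of index at most $n$ can be destabilized to an almost complex structure, extending a given destabilization along the negative end. Second, two stably homotopic almost contact structures on a closed connected $(2n-1)$--manifold are homotopic on the complement of a ball.

We use Weinstein cobordisms as in \cite{CE}. Such cobordisms, and strong caps, can be glued along contactomorphic ends after rescaling. A \dfn{Stein domain} is a regular sublevel set $V=\{\phi\leq c\}$ of an exhausting strictly plurisubharmonic function on a Stein manifold. It carries the symplectic form $\omega_\phi=-d(d\phi\circ i)$. We need the following known results.

\begin{enumerate}
\item[(A)] Let $U$ be a $2n$--dimensional cobordism built on a contact manifold $\partial_-U$ with handles of index at most $n$. Let $J$ be an almost complex structure on $U$ extending that of the symplectization of $\partial_-U$. If $n\geq3$, or if $n=2$ and $\partial_-U$ is overtwisted, then $U$ has a Weinstein structure that induces the given contact structure on $\partial_-U$ and is homotopic to $J$ relative to $\partial_-U$ \cite[Theorem 13.1]{CE}. This also holds if $n=2$ and there are only $1$--handles, since $SO(4)/U(2)$ is simply connected.

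\item[(B)] Every Weinstein domain is diffeomorphic to a Stein domain, by a map that preserves the contact structure on the boundary \cite[Theorem 13.5]{CE}.

\item[(C)] On a closed connected manifold, every almost contact structure is homotopic to an overtwisted contact structure, relative to any ball near which it is already standard. Overtwisted contact structures that are homotopic as almost contact structures are isotopic \cite{El89,BEM}.

\item[(D)] There is a closed connected overtwisted contact manifold $O_1$ of dimension $2n-1$ from which the standard sphere is obtained by attaching one Weinstein $n$--handle. Indeed, contact $(+1)$--surgery on a loose Legendrian sphere in the standard sphere (a stabilized unknot if $n=2$) is overtwisted \cite{CMP,DGS}, and a handle attachment undoes the surgery.

\item[(E)] Every closed connected contact manifold is the negative end of a connected Weinstein cobordism whose positive end is Stein fillable. See \cite{EH} for $n=2$, and \cite[Proposition 4.2]{CoEt} or \cite{La} for $n\geq3$.
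\end{enumerate}

Suppose $U$ is a Weinstein cobordism between connected manifolds $Y_-$ and $Y_+$, and $Y$ is another connected contact manifold. Attaching the handles of $U$ to $Y_-\#Y$, away from the summand $Y$, gives a Weinstein cobordism $U\#Y$ from $Y_-\#Y$ to $Y_+\#Y$. Smoothly it is the sum of $U$ and $Y\times[0,1]$ along an arc. It therefore has collapsing maps to $U$ and to $Y$, which restrict on the ends to the usual collapsing maps of a connected sum.

Finally, we say that a complex manifold $P$ has the \dfn{Oka property} if every continuous map from a Stein manifold to $P$ is homotopic to a holomorphic map. This property passes to products. It holds for complex homogeneous spaces by Grauert's theorem, and for elliptic manifolds by Gromov's \cite{Gr}. We refer to \cite{Fo} for this and for the other standard facts about Stein manifolds used below.

\section{Proof of Theorem~\ref{main}}

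All three theorems rest on the following lemma.

\begin{lem}\label{key}
Let $N$ be a connected stably complex filling of a nonempty closed contact manifold $(M,\xi)$ of dimension $2n-1$. Let $P$ be a connected projective manifold with the Oka property, and let $f\colon N\to P$ be continuous. Then $(M,\xi)$ has a connected strong cap $C$ over which $f|_M$ extends continuously. If $n\geq3$ and $P$ is simply connected, then $C$ can be taken simply connected.
\end{lem}

We first deduce the main theorem from it.

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a product $P$ of complex projective spaces and a map $f\colon M\to P$ such that $f^*\colon H^2(P;\R)\to H^2(M;\R)$ is onto. The complex bordism groups of a point vanish in odd degrees \cite{Mi}, and $P$ has only even-dimensional cells. Hence $\Omega^U_{2n-1}(P)=0$, so $f$ extends over a stably complex filling $N$ of $(M,\xi)$. After discarding closed components, $N$ is connected.

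Lemma~\ref{key} gives a strong cap $C$, simply connected if $n\geq3$, over which $f$ extends. Then $H^2(C;\R)\to H^2(M;\R)$ is onto. So Lemma~\ref{glue} applies to every form that weakly dominates $\xi$.
\end{proof}

As in \cite{EH,CoEt,La}, the cap in Lemma~\ref{key} consists of a Weinstein cobordism to a Stein fillable manifold, followed by the complement of the Stein filling in a projective manifold. The point is to carry the map $f$ through both pieces, which is done by the next two lemmas.

\begin{lem}\label{bord}
Let $N$ be a connected stably complex filling of a nonempty closed contact manifold $(M,\xi)$. Then there are a connected Weinstein cobordism $W$ from $(M,\xi)$ to a connected contact manifold $(M',\xi')$, a connected Weinstein domain $V$ with boundary $(M',\xi')$, and a continuous map $g\colon W\cup_{M'}V\to N$ that is the identity on $M$.
\end{lem}

\begin{lem}\label{stein}
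Let $V=\{\phi\leq c\}$ be a connected Stein domain of complex dimension $n\geq 2$. Let $P$ be a connected projective manifold with the Oka property, and let $f\colon V\to P$ be continuous. Then there are a connected projective manifold $Z$ of dimension $n$ with a K\"ahler form $\omega_Z$, a holomorphic embedding $j\colon V\to Z$, and a holomorphic map $p\colon Z\to P$, such that $j^*\omega_Z=\omega_\phi$ and $p\circ j$ is homotopic to $f$. If $P$ is simply connected, then $Z$ can be taken simply connected.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{key}]
Take $W$, $V$ and $g$ from Lemma~\ref{bord}. By (B) we may regard $V$ as a Stein domain. Apply Lemma~\ref{stein} to $f\circ g|_V$. Then $C'=Z\setminus\Int j(V)$ is a connected strong cap for $(M',\xi')$, so $C=W\cup_{M'}C'$ is a connected strong cap for $(M,\xi)$. The maps $f\circ g$ on $W$ and $p$ on $C'$ are homotopic on $M'$. They therefore combine to a map $C\to P$ extending $f|_M$.

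Both $W$ and $V$ are built on $M'$ with handles of index at least $n$. If $n\geq3$, it follows that $\pi_1(C)\cong\pi_1(C')\cong\pi_1(Z)$.
\end{proof}

Two earlier ideas enter the proof of Lemma~\ref{bord}. The use of complex bordism to find formal Weinstein cobordisms goes back to Bowden, Crowley and Stipsicz \cite{BCS}. Attaching two sets of handles to a common overtwisted manifold is the device of \cite{CoEt,La}, which Lazarev calls stacking.

\begin{proof}[Proof of Lemma~\ref{bord}]
\emph{Step 1: splitting $N$.} Choose a handle decomposition of $N$, ordered by index, with one $0$--handle and no $2n$--handles. Let $N_0$ be the union of the handles of index at most $n$. Its boundary $Y$ is connected, since $n\leq 2n-2$. Let $W_0=N\setminus\Int N_0$, read as a cobordism from $M$ to $Y$. Its handles have index between $1$ and $n-1$.

Reverse the stable complex structure on $W_0$ and destabilize it relative to $M$. By (A), $W_0$ becomes a Weinstein cobordism from $(M,\xi)$ to a contact manifold $(Y,\xi_1)$. The stable class of $\xi_1$ is the one that $Y$ inherits as the boundary of $N_0$. Next destabilize the structure on $N_0$ to an almost complex structure $J_0$. The almost contact structure that $J_0$ induces on $Y$ is stably homotopic to $\xi_1$. Hence it is homotopic to $\xi_1$ on the complement of a ball.

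\smallskip
\emph{Step 2: reaching $Y$ from an overtwisted manifold.} Take $O_1$ from (D), and let $U_0$ be the boundary connected sum of $O_1\times[0,1]$ and $N_0$ along $O_1\times\{1\}$. It is a cobordism from $O_1$ to $Y\#O_1$ with handles of index between $1$ and $n$. The almost complex structures on its two summands extend to one on $U_0$, so (A) makes it a Weinstein cobordism.

Put $O=O_1\#O_1$. Then $U_0\#O_1$ is a Weinstein cobordism from $O$ to a contact manifold $(Y\#O,\xi_2)$. The structure $\xi_2$ is overtwisted because of the added summand. By Step~1 it is homotopic to $\xi_1$ on the punctured copy of $Y$. Extending this homotopy over $Y\#O$, we find that $\xi_2$ is homotopic to $\xi_1\#\sigma$, where $\sigma$ is an almost contact structure on $O$ that is standard near the ball used for the sum. By (C) we may take $\sigma$ to be an overtwisted contact structure, and then $\xi_2$ is isotopic to $\xi_1\#\sigma$.

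By (E) there is a Weinstein cobordism $U_1$ from $(O,\sigma)$ to the boundary $S$ of a connected Weinstein domain $V_S$. Set
\[
U=(U_0\#O_1)\cup\bigl(U_1\#(Y,\xi_1)\bigr),\qquad W_1=W_0\,\natural\,V_S,
\]
where $\natural$ means joining $V_S$ to the positive end of $W_0$ by a Weinstein $1$--handle. These are Weinstein cobordisms, from $O$ and from $M$ respectively, with the same positive end $(Y,\xi_1)\#S$.

There are collapsing maps
\[
U_0\#O_1\to U_0\to N_0\subset N,\qquad U_1\#Y\to Y\subset N,\qquad W_1\to W_0\subset N.
\]
On $Y\#O$ and $Y\#S$, where their domains meet, each is homotopic to the collapse onto $Y$. So they combine to a map
\[
g\colon W_1\cup_{Y\#S}U\to N
\]
that is the identity on $M$ and constant on the negative end $O$ of $U$.

\smallskip
\emph{Step 3: stacking.} By (D) there is a two-component Legendrian link $\Lambda\subset O$ such that attaching Weinstein handles along $\Lambda$ gives a cobordism $E$ from $O$ to the standard sphere.

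Build $U$ on $O$ one handle at a time. Each attaching sphere is isotropic, of dimension at most $n-1$, in a manifold of dimension $2n-1$. After a small contact isotopy it misses $\Lambda$, and we take the handle thin enough to miss $\Lambda$ as well. Thus $\Lambda$ survives as a Legendrian link in $Y\#S$. Attach Weinstein handles along it there. Call the resulting cobordism $H$, and its positive end $(M',\xi')$.

Handles with disjoint attaching regions can be attached in either order. Hence
\[
U\cup H=E\cup U',
\]
where $U'$ is a Weinstein cobordism from the standard sphere to $(M',\xi')$. We define
\[
W=W_1\cup H,\qquad V=B^{2n}\cup U'.
\]

It remains to extend $g$. Let $T\subset U$ be the union of a collar of $O$ with the product $\nu(\Lambda)\times[0,1]$ traced out by a neighborhood of $\Lambda$. The set $T$ deformation retracts to $O$. So after a homotopy of $g$ on $W_1\cup U$, fixed on $M$, we may assume that $g$ is constant on $T$. Extend $g$ by the same constant over the handles of $H$. This defines maps on $W$ and on $U\cup H\supset U'$ that agree on $M'$. The union of $T$ and the handles of $H$ is a copy of $E$. So $g$ is constant on the negative end of $U'$, and it extends over $B^{2n}$.
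\end{proof}

Without the map $f$, Lemma~\ref{stein} is the theorem of Lisca and Mati\'c \cite{LM}, which builds on work of Stout \cite{St}. Demailly, Lempert and Shiffman showed that vector bundles can be extended over a projective compactification \cite[Theorem 1.8]{DLS}. We follow their idea of embedding $V$ with trivial normal bundle in an affine manifold. We give the whole argument because we also need to control the K\"ahler form and $\pi_1(Z)$.

\begin{proof}[Proof of Lemma~\ref{stein}]
Choose $c^+>c$ so that $\phi$ has no critical values in $[c,c^+]$. Then $\widehat V=\{\phi<c^+\}$ is a Stein manifold that deformation retracts to $V$. Replace $P$ by its product with a Grassmannian, and $f$ by its product with a map classifying $TV$. This does not change $\pi_1(P)$, and we can project to the original $P$ at the end. By the Oka property, $f$ is homotopic to the restriction of a holomorphic map $F\colon\widehat V\to P$. There is now an algebraic vector bundle $E_1$ on $P$ with $F^*E_1\cong T\widehat V$ as topological complex vector bundles.

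\smallskip
\emph{Step 1: an embedding with trivial normal bundle.} We use Jouanolou's trick. Embed $P$ in $\CP^k$, and let $Q$ be the set of pairs $(x,\Pi)$ with $x\in P$ and $\Pi$ a hyperplane not containing $x$. This is the complement of a hyperplane section of $P\times(\CP^k)^*$ in its Segre embedding, so it is a smooth affine variety. The projection $Q\to P$ is a bundle of affine spaces. It is therefore a homotopy equivalence, and by Cartan's Theorem~B the map $F$ lifts to a holomorphic map $\widetilde F\colon\widehat V\to Q$.

Since $Q$ is affine, it has an algebraic vector bundle $E_2$ such that $TQ\oplus E_2$ is trivial. Choose a proper holomorphic embedding $h\colon\widehat V\to\C^m$. Let $A_0$ be the total space of $E_1\oplus E_2\oplus\C^m$ over $Q$. It is a smooth affine variety, and the projection $p\colon A_0\to P$ is a homotopy equivalence. The map
\[
\iota=(\widetilde F,0,0,h)\colon\widehat V\to A_0
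\]
is a proper holomorphic embedding with $p\circ\iota=F$.

Let $r\geq m\geq n$ be the codimension of $\iota$. Topologically $\iota^*TA_0\cong T\widehat V\oplus\C^r$, so the normal bundle of $\iota$ is stably trivial. Because $\widehat V$ has the homotopy type of an $n$--complex, the normal bundle is trivial. By Grauert's theorem it is holomorphically trivial.

\smallskip
\emph{Step 2: compactifying $A_0$.} Embed $A_0$ as a closed subvariety of an affine space and take its projective closure. By Hironaka's theorem \cite{Hi}, blow-ups with centers at infinity give a projective manifold $A\supset A_0$ over which $p$ extends holomorphically. A large multiple of the pullback of the hyperplane at infinity, minus a suitable exceptional divisor, is an effective ample divisor $D$ with support $A\setminus A_0$. The map $\pi_1(A_0)\to\pi_1(A)$ is onto, so $A$ is simply connected if $P$ is.

Let $s_D$ be the section of $\mathcal O(D)$ defining $D$. Give $\mathcal O(D)$ a metric of positive curvature and put $\psi=-\log\|s_D\|^2$. Then $\psi$ is an exhausting strictly plurisubharmonic function on $A_0$, and $\omega_\psi$ extends to a K\"ahler form $\omega_A$ on $A$. Since $\iota$ is proper, we can choose $a\in\R$ and $c'\in(c,c^+)$ such that, with $K=\{\phi\leq c'\}$,
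\begin{equation}\label{levels}
\psi\circ\iota<a\ \text{ on } V,\qquad \psi\circ\iota>a+2\ \text{ on }\partial K.
\end{equation}

\smallskip
\emph{Step 3: approximation by a complete intersection.} Let $\mathcal I$ be the ideal sheaf of $\iota(\widehat V)$ in $A_0$. By Theorem~B, a holomorphic frame of the conormal bundle $\mathcal I/\mathcal I^2$ lifts to holomorphic functions $u=(u_1,\dots,u_r)$ on $A_0$ that vanish on $\iota(\widehat V)$. Let $\rho$ be a holomorphic retraction of a neighborhood of $\iota(\widehat V)$ onto $\widehat V$; see \cite[Lemma 2.1]{DLS}. Then $(x,w)=(\rho,u)$ identifies a neighborhood of $\iota(K)$ with a neighborhood of $K\times\{0\}$ in $\widehat V\times\C^r$.

Holomorphic functions on the affine variety $A_0$ are locally uniform limits of regular functions. Choose regular functions $v=(v_1,\dots,v_r)$ close to $u$ on a fixed compact neighborhood of $\iota(K)$. For large $l$, the divisor $lD$ is very ample and $v_i=s_i/s_D^l$ for sections $s_i$ of $\mathcal O(lD)$. By Bertini's theorem, after an arbitrarily small change of the $s_i$, all the successive intersections of their zero sets are transverse. Thus
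\[
Z=\{s_1=\dots=s_r=0\}\subset A
\]
is a projective manifold of dimension $n\geq2$. By the Lefschetz hyperplane theorem, $Z$ is connected and $\pi_1(Z)\cong\pi_1(A)$.

In the coordinates above, $v(x,w)$ is close to $w$, and by the Cauchy estimates it is $C^1$--close near $K\times\{0\}$. The implicit function theorem shows that $Z$ contains the graph of a small holomorphic function $w=w(x)$ defined near $K$. This graph is an open holomorphic embedding $j$ of a neighborhood of $K$ into $Z\cap A_0$, as close to $\iota$ as we wish. In particular $p\circ j|_V$ is homotopic to $f$, and \eqref{levels} holds with $j$ in place of $\iota$.

\smallskip
\emph{Step 4: the K\"ahler form.} Choose $\epsilon>0$ with $\epsilon|\phi|<\frac12$ on $K$. Let $\chi$ be a regularized maximum of the strictly plurisubharmonic functions $\psi\circ j$ and $a+1+\epsilon\phi$ on $K$. It is strictly plurisubharmonic. By \eqref{levels}, it equals $a+1+\epsilon\phi$ near $V$ and $\psi\circ j$ near $\partial K$. Hence $j_*\omega_\chi$ on $j(K)$ and $\omega_A|_Z$ elsewhere define a K\"ahler form on $Z$, whose pullback to $V$ is $\epsilon\,\omega_\phi$. Dividing by $\epsilon$ gives $\omega_Z$.
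\end{proof}

\section{Topology of symplectic caps}

To reach classes of odd degree we need targets $P$ with odd cohomology. Let $P_d\subset\CP^{d+1}$ be a smooth cubic hypersurface of odd dimension $d$. It has the Oka property: $P_1$ is a complex torus, and for $d\geq3$ Kaliman and Zaidenberg \cite[Theorem 1.1]{KZ} showed that $P_d$ is elliptic. For $d\geq3$ it is also simply connected.

\begin{proof}[Proof of Theorem~\ref{classes}]
A reversed strong cap is a stably complex filling, which proves one implication. For the other, let $N$ be a connected stably complex filling. We first find a map $f\colon N\to P$, with $P$ a product of Grassmannians and cubics, such that $f^*$ is onto in rational cohomology.

The Chern characters of complex vector bundles span $H^{\rm even}(N;\Q)$. So the even classes are spanned by pullbacks under finitely many maps to Grassmannians.

Now let $d$ be odd. By a theorem of Serre \cite{Se}, every class in $H^d(N;\Q)$ is the pullback of a rational class under some map $N\to S^d$. The group $H_d(P_d;\Q)$ has dimension $(2^{d+2}-2)/3>0$, and by Lefschetz theory it is spanned by vanishing cycles, which are spheres. So some map $S^d\to P_d$ is nonzero on $H^d(\,\cdot\,;\Q)$. Composing the two maps shows that every class in $H^d(N;\Q)$ is pulled back from $P_d$. Let $f$ be the product of enough maps of these two kinds.

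Lemma~\ref{key} gives a connected strong cap $C$ over which $f|_M$ extends, so $L(N)\subset L(C)$. By Poincar\'e--Lefschetz duality, each of these spaces has half the dimension of $H^*(M;\Q)$. They are therefore equal. If $L(N)$ vanishes in degree one, we can omit the factors $P_1$ and still have $L(N)\subset L(C)$. Then $P$ is simply connected, and so is $C$ when $n\geq3$.

Finally, let $M$ be connected. Choose a map from $M$ to a product $P$ of Grassmannians that is onto in even rational cohomology. As in the proof of Theorem~\ref{main}, $\Omega^U_{2n-1}(P)=0$, so the map extends over a connected stably complex filling $N$. Then $L(N)$ contains $H^{\rm even}(M;\Q)$. The latter has half the dimension of $H^*(M;\Q)$, so equality holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inject}]
We may assume that $M=\partial X$ is nonempty. Since $X$ is a connected stably complex filling of $M$, Theorem~\ref{classes} gives a strong cap $C$ with $L(C)=L(X)$. The class of $\omega|_{TM}$ lies in $L(X)\otimes\R$. So by Lemma~\ref{glue}, $\omega$ extends to a symplectic form $\widehat\omega$ on $\widehat X=X\cup_MC$.

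Every rational class on $X$ agrees on $M$ with a class on $C$. By the Mayer--Vietoris sequence, $H^*(\widehat X;\Q)\to H^*(X;\Q)$ is onto. Dually, $H_*(X;\Q)\to H_*(\widehat X;\Q)$ is injective.

Suppose that $[\omega]$ is rational. The classes in $H^2(\widehat X;\R)$ that restrict to $[\omega]$ form an affine subspace defined over $\Q$, so its rational points are dense in it. The directions of this subspace are spanned by the classes of finitely many closed forms that vanish on $X$. Adding a suitable small combination of these forms to $\widehat\omega$ keeps it symplectic and makes its class rational.
\end{proof}

\end{document}
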